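\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[centering,vscale=0.72,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmintro}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}
\newtheorem{warning}[equation]{Warning}

\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\Spc}{\mathbf{Spc}}
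\newcommand{\pD}[1]{{}^{#1}\mathcal D}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Aspherical stratifications of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every algebraic stratification of a complex quasi-projective variety has an algebraic Whitney refinement whose exit path $\infty$-category is an ordinary category. This extends Artin's theorem on $K(\pi,1)$ neighbourhoods from local systems to constructible sheaves, and from small open subsets to whole varieties with arbitrary singularities. For the same fixed stratification, the constructible derived category over any field is the derived category of perverse sheaves, for every perversity. We also show that Beilinson's equivalence holds for every perversity on every variety over an algebraically closed field, which answers a question of Beilinson over such fields.
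\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\paragraph{\textbf{Context.}}
M.\ Artin proved that a smooth complex variety is covered by Zariski open subsets which are $K(\pi,1)$ spaces \cite[Exp.\ XI]{SGA4}. On such a subset, the homotopy theory of local systems reduces to the representation theory of a group. The present paper is about the corresponding statement for constructible sheaves.

\medskip

On a stratified space $(X,P)$ the fundamental groupoid is replaced by MacPherson's category of exit paths $\Pi_1(X,P)$, see \cite{Tre09,Woo09}. Its representations are the constructible sheaves of sets or of modules. To describe constructible complexes one needs Lurie's $\infty$-category $\Pi_\infty(X,P)$, of which $\Pi_1(X,P)$ is the homotopy category. The result is the exodromy equivalence, which we use in the functorial form established by Porta and Teyssier:

\begin{thmintro}[{\cite[Theorem A.9.3]{HA}, \cite[Theorem 5.4.1 \& Proposition 6.2.3]{PT22}}]\label{intro:exodromy}
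Let $(X,P)$ be a Whitney stratified complex variety and let $\cE$ be a compactly generated $\infty$-category. There is an equivalence
\[ \Cons_P(X;\cE)\simeq \Fun\big(\Pi_\infty(X,P),\cE\big) \]
compatible with pullback along stratified maps.
\end{thmintro}

The higher morphisms of $\Pi_\infty(X,P)$ can be nontrivial even when all strata are contractible. For $\bP^1=\mathbb A^1\sqcup\{\infty\}$, the space of exit paths from $\infty$ to a point of $\mathbb A^1$ is a circle. In this example they disappear once $0$ is made into a stratum, and one may ask whether they can always be removed by refining. A triangulation removes them, but it is not algebraic.

\medskip

The existing results start from a given stratification. {\O}rsnes Jansen \cite{OJ20} computes mapping spaces from links and shows that they are discrete for reductive Borel--Serre compactifications. Lunts and Schn\"urer \cite{LS26} show that if the strata and links are aspherical, and the fundamental groups of the links inject into those of the strata, then the constructible derived category is the derived category of constructible sheaves of arbitrary rank. They verify this for toric varieties, and they obtain partial results on the more delicate case of finite rank. To our knowledge, stratifications of this kind were not known to exist on a general variety.

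\medskip

\paragraph{\textbf{Main result.}}
We show that they exist, and that they can be taken as fine as one wishes. A group is called \emph{poly-free} if it has a finite chain of normal subgroups with finitely generated free quotients.

\begin{thmintro}[See Theorems \ref{thm:existence}, \ref{thm:truncated} and \ref{thm:profinite}]\label{intro:main}
Let $X$ be a complex quasi-projective variety. Every algebraic stratification of $X$ admits an algebraic Whitney refinement $P$, with affine strata, such that:
\begin{enumerate}\itemsep=0.2cm
\item the functor $\Pi_\infty(X,P)\to\Pi_1(X,P)$ is an equivalence;
\item for all $x,y\in X$, the group $G=\Aut(y)$ is poly-free, and $\Hom(x,y)$ is a finite disjoint union of coset spaces $G/H$ with $H$ poly-free;
\item every $P$-constructible sheaf of $\pi$-finite spaces receives an effective epimorphism from a $P$-constructible sheaf of finite sets.
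\end{enumerate}
\end{thmintro}

Thus, after an algebraic refinement, MacPherson's original category classifies constructible complexes, sheaves of spectra and sheaves of spaces. Point (3) is the profinite counterpart of (1). It corresponds to the fact that Artin's neighbourhoods are also $K(\pi,1)$ for the \'etale topology.

\medskip

Quasi-projectivity enters through a finite map to projective space, and we do not know whether it can be dropped. The theorem fails for compact K\"ahler manifolds, see Remark \ref{rem:K3}.

\medskip

\paragraph{\textbf{Summary of the proof.}}
Let $T$ be a stratum and let $B$ be a small conical neighbourhood of a point $x$. The space of exit paths from $x$ to a point of $T$ is the homotopy fibre of $T\cap B\to T$. Its discreteness is a condition on the embedding $T\subset X$ which does not involve the other strata. So it is enough to find, in every irreducible subvariety, a dense open subset satisfying this condition at all points of its closure. Artin's theorem takes care of the points of $T$ itself. The new difficulty is at the boundary, which is arbitrarily singular and which grows each time $T$ is shrunk.

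\medskip

By Noether normalization we reduce to open subsets of $\bP^n$. We project from a point that lies off the hypersurface to be removed, and we apply induction to the complement of the discriminant. Near any point of $\bP^n$ other than the centre, the resulting open set is a bundle of punctured discs inside a bundle of punctured lines. Near the centre it is a bundle of annuli. In both cases the group of the small fibre is a free factor of the group of the large one, and this is what makes the induction work. Along with the fundamental groups, the induction controls their profinite completions and the cohomology of local systems of finite rank. The choice of a projection that is finite on the bad locus is also the starting point of Nori's paper \cite{Nor02}.

\medskip

\paragraph{\textbf{Applications to perverse sheaves.}}
Let $k$ be a field. Beilinson \cite{Bei87} proved that $\cD^b_c(X;k)$ is the bounded derived category of perverse sheaves of middle perversity. In the remarks following his theorem he notes that the statement usually fails for a fixed stratification, and he asks whether it holds for other perversities, for instance for ordinary constructible sheaves. The case of ordinary sheaves was settled by Nori \cite{Nor02} in characteristic zero and by Barrett \cite{Bar20} over any algebraically closed field. In these theorems the stratification is allowed to vary.

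\medskip

For a fixed stratification the equivalence is known for triangulations \cite{Pol97}. For the middle perversity it is also known for stratifications by affine spaces \cite{BGS96} and for Guminov's realizable stratifications \cite[\S4]{Gum24}. We refer to \cite{CW26} for a recent study of this property. We obtain one stratification that works for all fields and all perversities:

\begin{thmintro}[See Theorem \ref{thm:fixed}]\label{intro:fixed}
The refinement $P$ of Theorem \ref{intro:main} can be chosen so that, for every field $k$ and every perversity $p$, the realization functor
\[ \cD^b\big(\Perv^p_P(X;k)\big)\longrightarrow \cD^b_P(X;k) \]
is an equivalence. On both sides the stalks are finite dimensional.
\end{thmintro}

In particular the groups $\Hom(F,F[i])$, which govern the derived moduli of perverse sheaves of \cite{HPT26}, are for such $P$ the Yoneda groups of the abelian category $\Perv^p_P(X;k)$.

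\medskip

The geometry gives Theorem \ref{intro:fixed} for $p=0$. To pass to other perversities we prove a second result, of a formal nature: the perversities for which the realization functor is an equivalence are stable under minimum and maximum (Proposition \ref{prop:lattice}). It applies equally when the stratification varies. Together with the theorems of Nori and Barrett, it settles the remaining cases of Beilinson's question over algebraically closed fields:

\begin{thmintro}[See Corollary \ref{cor:Beilinson}]\label{intro:Beilinson}
Let $X$ be a complex variety and $k$ a field. Alternatively, let $X$ be a variety over an algebraically closed field in which $\ell$ is invertible, and $k$ a finite extension of $\mathbb F_\ell$ or $\mathbb Q_\ell$. For every perversity $p$, the realization functor
\[ \cD^b\big(\Perv^p(X;k)\big)\longrightarrow \cD^b_c(X;k) \]
is an equivalence.
\end{thmintro}

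For the middle perversity this deduces Beilinson's theorem from Nori's by Verdier duality, without vanishing cycles.

\section{Stratified varieties and local systems}

A variety is a reduced separated scheme of finite type, over $\C$ unless we say otherwise. Complex varieties carry the analytic topology, and the Zariski topology is always named. An \emph{algebraic stratification} is a finite partition into Zariski locally closed subsets. It is \emph{Whitney} if the strata are smooth and connected and satisfy the frontier condition and Whitney's condition (b). We then write $P$ for the poset of strata and $j_T\colon T\to X$ for the inclusion of a stratum. All our spaces have finite dimension, so sheaves and hypersheaves agree.

\subsection{Exit paths}

\begin{recollection}\label{rec:Whitney}
Let $(X,P)$ be a Whitney stratified quasi-projective variety.
\begin{enumerate}\itemsep=0.2cm
\item By the theory of Thom and Mather, every $x\in X$ has a conical neighbourhood $B\cong\mathbb R^d\times C(Y)$, see \cite{Mat12} and \cite[Part I, \S1.4]{GM88}. Shrinking both factors gives a fundamental system of neighbourhoods $B_\varepsilon\subset B$. For every stratum $T$ we put $T_x\coloneqq T\cap B$. This space has the homotopy type of a finite complex, and the inclusions $T\cap B_\varepsilon\subset T_x$ are homotopy equivalences.

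\item Under Theorem \ref{intro:exodromy}, the stalk of a sheaf at $x$ is the value of the corresponding functor at $x$. If $L$ is a locally constant sheaf of spaces on $T$, then $j_{T,\ast}L$ is $P$-constructible \cite[Proposition 6.7.1]{PT22}. By (1), its stalk at $x$ is $\Gamma(T_x,L)$. The same holds for complexes of vector spaces and derived pushforward.

\item The $\infty$-category $\Pi_\infty(X,P)$ is finite \cite[Theorem 0.4.3]{HPT24}.
\end{enumerate}
\end{recollection}

We write $h_x$ for the constructible sheaf of spaces corresponding to $\Map(x,-)$. The following description is well known, compare \cite{Woo09,OJ20}.

\begin{lem}\label{lem:mapping}
For every stratum $T$, the sheaf $h_x|_T$ is the local system of homotopy fibres of the inclusion $T_x\to T$.
\end{lem}

\begin{proof}
Identify locally constant sheaves of spaces on $T$ with spaces over $\Pi_\infty(T)$. For such a sheaf $L$ we have, naturally in $L$,
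\[ \Map(h_x|_T,L)\simeq\Map(h_x,j_{T,\ast}L)\simeq (j_{T,\ast}L)_x\simeq\Gamma(T_x,L)\simeq\Map_{/\Pi_\infty(T)}(\Pi_\infty(T_x),L)\ . \]
The claim follows from the Yoneda lemma.
\end{proof}

\subsection{Poly-free groups}

Poly-free groups are finitely generated. A subgroup of finite index in a poly-free group is poly-free. We write $\widehat G$ for the profinite completion of $G$. A space is \emph{$\pi$-finite} if it is truncated, has finitely many components, and has finite homotopy groups.

\begin{recollection}\label{rec:groups}
\hfill
\begin{enumerate}\itemsep=0.2cm
\item Let $1\to F\to G\to G'\to1$ be exact, with $F$ finitely generated free and $G'$ poly-free. Then $G$ is poly-free and $1\to\widehat F\to\widehat G\to\widehat{G'}\to1$ is exact. Moreover, poly-free groups are \emph{good}, meaning that $H^\ast(\widehat G,M)\cong H^\ast(G,M)$ for every finite module $M$. See \cite[Chapter I, \S2.6, Exercise 2]{Ser97}.

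\item If $G$ is good and $K$ is $\pi$-finite, then
\[ \colim_N\Map(B(G/N),K)\to\Map(BG,K) \]
is an equivalence, where $N$ runs over the normal subgroups of finite index. This follows by induction on the Postnikov tower of $K$, see \cite[\S\S4 and 6]{AM69}.
\end{enumerate}
\end{recollection}

\subsection{Locally finite local systems}

Fix a field $k$. In this subsection $T$ and $T'$ are connected manifolds with finitely generated fundamental groups. For sheaves of vector spaces, $f_\ast$ denotes the underived pushforward.

\begin{defin}
A local system of $k$-vector spaces on $T$ is \emph{locally finite} if it is the union of its local subsystems of finite rank. It is \emph{lf-injective} if it is an injective object of the category of locally finite local systems.
\end{defin}

This category is a locally noetherian Grothendieck category. Hence it has enough injectives, and filtered colimits of injectives are injective \cite[Chapter II]{Gab62}.

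\begin{lem}\label{lem:injective}
Let $I$ be lf-injective on $T$.
\begin{enumerate}\itemsep=0.2cm
\item If $M$ is locally finite, then $M\otimes I$ is lf-injective.
\item We have $H^1(T,I)=0$.
\item If $\rho\colon T\to T'$ is a finite covering, then $\rho_\ast I$ is lf-injective.
\item Let $g\colon W\to T$ and $\pi\colon T\to T'$ be continuous maps of manifolds such that $\varpi\coloneqq\pi\circ g$ is a fibre bundle with connected fibres. Then $\varpi_\ast g^\ast I$ is lf-injective. In particular, $\sigma^\ast I$ is lf-injective for every continuous section $\sigma$ of $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $M$ has finite rank, the functor $\Hom(-,M\otimes I)=\Hom(-\otimes M^\vee,I)$ is exact. The general case follows by passing to the union.

(2) A class in $H^1(T,I)$ is an extension $0\to I\to I'\to k\to0$ of local systems. Let $v\in I'$ lift $1$ and let $\gamma_1,\dots,\gamma_r$ generate $\pi_1(T)$. The vectors $\gamma_iv-v$ lie in a finite dimensional subrepresentation $L\subset I$, so $L+kv$ is a subrepresentation. Thus $I'$ is locally finite and the extension splits.

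(3) Both $\rho^\ast$ and $\rho_\ast$ preserve local finiteness, and $\rho_\ast$ is right adjoint to the exact functor $\rho^\ast$.

(4) The functor $\varpi_\ast$ takes invariants under the fundamental group of the fibre. So $M\coloneqq\varpi_\ast g^\ast I$ is the union of the $\varpi_\ast g^\ast L$ for $L\subset I$ of finite rank, and it is locally finite. Embed the constant sheaf $k$ on $T'$ into an lf-injective $J$. The induced monomorphism $I\to I\otimes\pi^\ast J$ splits. Therefore $M$ is a direct summand of
\[ \varpi_\ast\big(g^\ast I\otimes\varpi^\ast J\big)\cong M\otimes J\ , \]
which is lf-injective by (1).
\end{proof}

The next lemma is a form of the argument with universal extensions in \cite[\S2.1]{Bei87}.

\begin{lem}\label{lem:curves}
Let $\pi\colon T\to T'$ be a fibre bundle whose fibre has the homotopy type of a finite connected graph. Assume that $H^2(T',J)=0$ for every lf-injective $J$ on $T'$. Then $R^q\pi_\ast I=0$ for every $q>0$ and every lf-injective $I$ on $T$.
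\end{lem}

\begin{proof}
Only $q=1$ needs an argument. Cohomology of a finite graph commutes with filtered colimits, so $R^1\pi_\ast I$ is locally finite. If it is nonzero, it contains some $N\neq0$ of finite rank. The local system $I_1\coloneqq I\otimes\pi^\ast N^\vee$ is lf-injective, and $R^1\pi_\ast I_1=R^1\pi_\ast I\otimes N^\vee$ has a nonzero global section. The Leray spectral sequence gives an exact sequence
\[ H^1(T,I_1)\to H^0(T',R^1\pi_\ast I_1)\to H^2(T',\pi_\ast I_1)\ . \]
The left term vanishes by Lemma \ref{lem:injective}-(2). The right term vanishes by Lemma \ref{lem:injective}-(4) and the assumption. This is a contradiction.
\end{proof}

\section{Faithful $t$-structures}

This section is independent of the geometric constructions that follow it.

\subsection{A criterion}

Let $\cD$ be a stable $\infty$-category with a bounded $t$-structure, indexed cohomologically, and let $\cA$ be its heart. The $t$-structure is \emph{faithful} if the realization functor $\cD^b(\cA)\to\cD$ is an equivalence. Condition (3) below is the existence of silly filtrations in the sense of Positselski \cite[Appendix B]{Pos11}.

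\begin{lem}\label{lem:criterion}
The following are equivalent:
\begin{enumerate}\itemsep=0.2cm
\item the $t$-structure is faithful;
\item for $A,B\in\cA$ and $q>0$, every morphism $A\to B[q]$ is killed by some monomorphism $B\to B'$ of $\cA$;
\item every $K\in\cD$ admits a morphism $K\to K'$ with $K'\in\cD^{\leqslant0}$ and with cofibre in $\cD^{\geqslant0}$.
\end{enumerate}
\end{lem}

\begin{proof}
The equivalence of (1) and (2) is \cite[Proposition 3.1.16]{BBD82}, see also \cite[Lemma 1.4]{Bei87}. If (1) holds, represent $K$ by a bounded complex in $\cA$ and let $K'$ be its quotient by the terms of positive degree. This gives (3).

Assume (3) and let $\alpha\colon A[-q]\to B$ with $q>0$. The cofibre $K$ of $\alpha$ lies in $\cD^{\geqslant0}$, and $B\to H^0(K)$ is a monomorphism. Choose $K\to K'$ as in (3). Then $K'$ lies in $\cD^{\geqslant0}$, hence in $\cA$, and $H^0(K)\to K'$ is a monomorphism. So $B\to K'$ is a monomorphism which kills $\alpha$.
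\end{proof}

\subsection{Changing the perversity}

\begin{notation}\label{not:settings}
Let $X$ be a variety of dimension $n$. We let $\cD$ be one of the following categories of bounded constructible complexes with finite dimensional stalks:
\begin{enumerate}[(i)]\itemsep=0.1cm
\item $\cD^b_P(X;k)$, for $X$ complex, $P$ a Whitney stratification and $k$ a field;
\item $\cD^b_c(X;k)$, for $X$ complex and $k$ a field;
\item $\cD^b_c(X;k)$, for $X$ over an algebraically closed field in which $\ell$ is invertible and $k$ a finite extension of $\mathbb F_\ell$ or $\mathbb Q_\ell$.
\end{enumerate}
The symbols $\cD^{\leqslant i}$, $\tau^{\leqslant i}$ and $\cH^i$ without further decoration refer to the standard $t$-structure.
\end{notation}

\begin{recollection}[{\cite[\S\S2.1--2.2]{BBD82}}]
A \emph{perversity} is a function $p\colon\{0,\dots,n\}\to\mathbb Z$ such that
\[ 0\leqslant p(m)-p(m+1)\leqslant2\qquad\text{for }0\leqslant m<n\ . \]
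Here $m$ stands for the algebraic dimension. A perversity defines a bounded $t$-structure on $\cD$ with
\[ \pD{p}^{\leqslant0}=\big\{K\ \big|\ i\leqslant p(\dim\supp\cH^iK)\text{ whenever }\cH^iK\neq0\big\}\ . \]
Its heart is denoted by $\Perv^p_P(X;k)$ or $\Perv^p(X;k)$. The perversity $p=0$ gives the standard $t$-structure and $p(m)=-m$ is the middle perversity. Verdier duality exchanges $\pD{p}^{\leqslant0}$ and $\pD{p^\ast}^{\geqslant0}$, where $p^\ast(m)=-2m-p(m)$. We have $\cD^{\leqslant p(n)}\subset\pD{p}^{\leqslant0}\subset\cD^{\leqslant p(0)}$, and therefore $\pD{p}^{\geqslant0}\subset\cD^{\geqslant p(n)}$.
\end{recollection}

We call $p$ faithful if its $t$-structure is. Faithfulness is unchanged when a constant is added to $p$. It is also unchanged when $p$ is replaced by $p^\ast$, because condition (3) of Lemma \ref{lem:criterion} is self-dual up to a shift.

\begin{prop}\label{prop:lattice}
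If $p$ and $p'$ are faithful perversities, then so are $\min(p,p')$ and $\max(p,p')$.
\end{prop}

\begin{proof}
Both functions are perversities, and by duality it is enough to treat $r\coloneqq\min(p,p')$. We check condition (3) of Lemma \ref{lem:criterion}. Let $K\in\cD$. Applying that condition alternately for $p$ and for $p'$, we obtain a sequence
\[ K=K_0\to K_1\to K_2\to\cdots \]
with $K_s\in\pD{p}^{\leqslant0}$ for $s$ odd and $K_s\in\pD{p'}^{\leqslant0}$ for $s\geqslant2$ even. The cofibre of each arrow lies in $\pD{p}^{\geqslant0}$ or in $\pD{p'}^{\geqslant0}$, and both are contained in $\pD{r}^{\geqslant0}$. Hence the cofibre of $K\to K_s$ lies in $\pD{r}^{\geqslant0}\subset\cD^{\geqslant r(n)}$. It follows that there are integers $a\leqslant b$ such that all the $K_s$ have their cohomology sheaves in degrees $[a,b]$.

For a fixed integer $i$, the sets $\{m\mid p(m)\geqslant i\}$ and $\{m\mid p'(m)\geqslant i\}$ are initial segments of $\{0,\dots,n\}$. So one of them equals their intersection, which is $\{m\mid r(m)\geqslant i\}$. Consequently:
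\begin{itemize}
\item[($\ast$)] for all $i$ and all $s\geqslant2$, at least one of the objects $\cH^i(K_{s-1})[-i]$ and $\cH^i(K_s)[-i]$ lies in $\pD{r}^{\leqslant0}$.
\end{itemize}

Put $N\coloneqq b-a+2$ and $M\coloneqq{}^r\tau^{\geqslant1}K_N$. For $s\leqslant N$ let $u_s\colon K_s\to K_N\to M$ be the composite. We claim that for $a-1\leqslant i\leqslant b$, the morphism $u_{b+1-i}$ vanishes on $\tau^{\leqslant i}K_{b+1-i}$. For $i=a-1$ this truncation is zero. Let $a\leqslant i\leqslant b$, put $s\coloneqq b+2-i\geqslant2$, and assume that $u_s$ vanishes on $\tau^{\leqslant i-1}K_s$. Then the restriction of $u_s$ to $\tau^{\leqslant i}K_s$ factors through $\cH^i(K_s)[-i]$. Therefore the restriction of $u_{s-1}$ to $\tau^{\leqslant i}K_{s-1}$ factors as
\[ \tau^{\leqslant i}K_{s-1}\to\cH^i(K_{s-1})[-i]\to\cH^i(K_s)[-i]\to M\ . \]
Since $M\in\pD{r}^{\geqslant1}$, this composite vanishes by ($\ast$). This proves the claim.

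For $i=b$ we obtain $u_1=0$. Thus $K\to K_N$ lifts to a morphism $\varphi\colon K\to{}^r\tau^{\leqslant0}K_N$. A morphism has its cofibre in $\pD{r}^{\geqslant0}$ if and only if it induces an isomorphism on ${}^rH^j$ for $j<0$ and a monomorphism on ${}^rH^0$. This holds for $K\to K_N$, hence for $\varphi$. So $\varphi$ is the required morphism.
\end{proof}

\begin{thm}\label{thm:perversities}
In each of the settings of Notation \ref{not:settings}, if the standard $t$-structure on $\cD$ is faithful, then every perversity is faithful.
\end{thm}

\begin{proof}
By assumption the constant perversities are faithful. By duality, so are the perversities $m\mapsto c-2m$ for $c\in\mathbb Z$. Every perversity $p$ satisfies
\[ p(m)=\min_{0\leqslant l\leqslant n}\ \max\big(p(l),\ p(l)+2(l-m)\big)\ . \]
Indeed, $p(l)\geqslant p(m)$ if $l\leqslant m$, and $p(l)+2(l-m)\geqslant p(m)$ if $l\geqslant m$, and the term $l=m$ equals $p(m)$. We conclude by Proposition \ref{prop:lattice}.
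\end{proof}

\section{Artin strata}

\subsection{Incompressible open subsets}

\begin{defin}\label{def:incompressible}
Let $T$ be a connected aspherical manifold whose fundamental group $G$ is poly-free. An open subset $W\subset T$, possibly empty, is \emph{incompressible} in $T$ if:
\begin{enumerate}[(a)]\itemsep=0.2cm
\item $W$ has finitely many components, each of them is aspherical with poly-free fundamental group $H$, and the maps $H\to G$ and $\widehat H\to\widehat G$ are injective;
\item $H^q(W,I)=0$ for every $q>0$, every field $k$ and every lf-injective local system $I$ of $k$-vector spaces on $T$.
\end{enumerate}
\end{defin}

\begin{defin}\label{def:Artin}
Let $X$ be a variety. A smooth irreducible affine locally closed subvariety $T\subset X$ is an \emph{Artin stratum} of $X$ if:
\begin{enumerate}\itemsep=0.2cm
\item $T$ is aspherical, $\pi_1(T)$ is poly-free, and $T$ is incompressible in itself;
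\item every $x\in X$ has a fundamental system of open neighbourhoods $V$ such that $T\cap V$ is incompressible in $T$.
\end{enumerate}
An \emph{Artin stratification} is a Whitney stratification whose strata are Artin strata.
\end{defin}

Condition (2) depends only on the closure of $T$ in $X$. It persists when $X$ is replaced by a locally closed subvariety containing $T$.

\begin{lem}\label{lem:finite}
Let $f\colon Y\to X$ be a finite morphism and let $U$ be an Artin stratum of $X$ which is Zariski open. Assume that $T\coloneqq f^{-1}(U)$ is irreducible and \'etale over $U$. Then $T$ is an Artin stratum of $Y$.
\end{lem}

\begin{proof}
The map $\rho\colon T\to U$ is finite \'etale. So $T$ is smooth, affine and aspherical, and $\pi_1(T)$ is poly-free.

Let $W$ be incompressible in $U$. We claim that any union of components of $\rho^{-1}(W)$ is incompressible in $T$. There are finitely many components, and they are aspherical. The fundamental group $H_1$ of any of them has finite index in the fundamental group $H$ of a component of $W$. Hence $H_1$ is poly-free and $\widehat{H_1}\to\widehat H$ is injective. So $H_1$ injects into $\pi_1(U)$, and a fortiori into $\pi_1(T)$, and likewise for the completions. This gives (a). Condition (b) follows from Lemma \ref{lem:injective}-(3) and the equality $H^q(\rho^{-1}(W),I)=H^q(W,\rho_\ast I)$.

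Taking $W=U$ gives condition (1). For (2), let $y\in Y$. Choose pairwise disjoint open neighbourhoods $O_1,\dots,O_r$ of the points of $f^{-1}(f(y))$, with $O_1\ni y$ arbitrarily small. Since $f$ is closed, there is an open neighbourhood $V$ of $f(y)$ such that $f^{-1}(V)\subset\bigcup O_i$ and $U\cap V$ is incompressible. The intersection of $T$ with $O_1\cap f^{-1}(V)$ is a union of components of $\rho^{-1}(U\cap V)$, so the claim applies.
\end{proof}

\subsection{The case of projective space}

The geometric content of the paper is in the following statement.

\begin{prop}\label{prop:projective}
For every Zariski closed subset $Z_0\subsetneq\bP^n$, there is a Zariski open subset $U\subset\bP^n\smallsetminus Z_0$ which is an Artin stratum of $\bP^n$.
\end{prop}

For $n=0$ take $U=\bP^0$. In the rest of this subsection $n\geqslant1$, and we assume the proposition for $\bP^{n-1}$.

\begin{construction}\label{constr}
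Choose a squarefree homogeneous polynomial $f$ of degree $e\geqslant1$ vanishing on $Z_0$, and put $Z\coloneqq\{f=0\}$. Choose coordinates such that the point $o\coloneqq[0:\dots:0:1]$ is not on $Z$. After scaling, $f$ is monic of degree $e$ in $x_n$. Its discriminant $\delta(x_0,\dots,x_{n-1})$ is nonzero, since $f$ is squarefree. Let
\[ \pi\colon\bP^n\smallsetminus\{o\}\to\bP^{n-1} \]
be the projection from $o$. By induction there is a Zariski open Artin stratum $U'$ of $\bP^{n-1}$ on which $x_0\cdots x_{n-1}\,\delta$ does not vanish. We put
\[ U\coloneqq\pi^{-1}(U')\smallsetminus Z\ , \]
and we still write $\pi$ for the map $U\to U'$.
\end{construction}

For $i<n$, the chart $A_i\coloneqq\{x_i\neq0\}\subset\bP^{n-1}$ contains the whole of $U'$. The coordinate $z=x_n/x_i$ identifies $\pi^{-1}(A_i)$ with $A_i\times\C$. There $Z$ is the zero set of a monic polynomial in $z$, and we write $Z_t\subset\C$ for its set of roots over $t\in A_i$. For $t\in U'$ there are $e$ distinct roots. Hence $\pi\colon U\to U'$ is a fibre bundle with fibres $\C\smallsetminus Z_t$.

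\begin{lem}\label{lem:global}
The variety $U$ is smooth, irreducible and affine, and it satisfies condition (1) of Definition \ref{def:Artin}. If $I$ is lf-injective on $U$, then $\pi_\ast I$ is lf-injective on $U'$ and $R^q\pi_\ast I=0$ for $q>0$.
\end{lem}

\begin{proof}
The variety $U$ is a nonempty principal open subset of $U'\times\mathbb A^1$. The base and the fibre of $\pi$ are aspherical, hence so is $U$, and the sequence
\[ 1\to\pi_1(\C\smallsetminus Z_t)\to\pi_1(U)\to\pi_1(U')\to1 \]
is exact. Thus $\pi_1(U)$ is poly-free. The assertions on $I$ follow from Lemma \ref{lem:injective}-(4) and Lemma \ref{lem:curves}. They give $H^q(U,I)=H^q(U',\pi_\ast I)=0$ for $q>0$.
\end{proof}

\begin{lem}\label{lem:freefactor}
Let $W'$ be incompressible in $U'$. Let $W\subset U$ be an open subset such that $\pi$ restricts to a fibre bundle $W\to W'$. Assume that each fibre $W_t$ is connected and that $\pi_1(W_t)$ maps isomorphically onto a free factor of $\pi_1(\C\smallsetminus Z_t)$. Then $W\subset U$ satisfies condition (a) of Definition \ref{def:incompressible}.
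\end{lem}

\begin{proof}
The components of $W$ correspond to those of $W'$. They are aspherical, because the components of $W'$ and the plane domains $W_t$ are. For each component, the inclusion into $U$ induces a morphism of exact sequences of fundamental groups
\[ \begin{array}{ccccccccc}
1&\to&E&\to&H&\to&H'&\to&1\\
&&\downarrow&&\downarrow&&\downarrow&&\\
1&\to&F&\to&G&\to&G'&\to&1
\end{array} \]
where $E=\pi_1(W_t)$ and $F=\pi_1(\C\smallsetminus Z_t)$. By Recollection \ref{rec:groups}-(1), the group $H$ is poly-free and both rows remain exact after profinite completion. The left arrow has a retraction, so it is injective before and after completion. The right arrow is injective before and after completion by the assumption on $W'$. Hence the same holds for the middle arrow.
\end{proof}

\begin{lem}\label{lem:offcentre}
Every point $x\neq o$ of $\bP^n$ has arbitrarily small open neighbourhoods $V$ such that $U\cap V$ is incompressible in $U$.
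\end{lem}

\begin{proof}
Choose $i<n$ such that $x'\coloneqq\pi(x)$ lies in $A_i$, and write $x=(x',z_1)\in A_i\times\C$. Let $z_1,\dots,z_m$ be the distinct elements of $\{z_1\}\cup Z_{x'}$. Choose $r>0$ so small that the closed discs of radius $r$ around these points are disjoint. Let $D_j$ be the open disc of radius $r$ and $\Delta_j$ the closed disc of radius $r/2$ around $z_j$.

The roots of a monic polynomial depend continuously on its coefficients, and $U'$ is an Artin stratum. So $x'$ has arbitrarily small open neighbourhoods $V'\subset A_i$ such that $Z_t\subset\bigcup_j\Delta_j$ for all $t\in V'$ and such that $W'\coloneqq U'\cap V'$ is incompressible in $U'$. As $r$ and $V'$ shrink, the sets $V\coloneqq V'\times D_1$ form a fundamental system of neighbourhoods of $x$. Put
\[ W^+\coloneqq(W'\times\C)\smallsetminus Z\ ,\qquad W_j\coloneqq(W'\times D_j)\smallsetminus Z\ , \]
so that $U\cap V=W_1$.

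Over $W'$ the roots are distinct and stay away from the boundary of $D_1$. Hence $W_1\to W'$ is a fibre bundle with fibres $D_1\smallsetminus Z_t$. By van Kampen's theorem, $\pi_1(D_1\smallsetminus Z_t)$ is a free factor of $\pi_1(\C\smallsetminus Z_t)$. Lemma \ref{lem:freefactor} gives condition (a).

\smallskip

We turn to (b). Let $I$ be lf-injective on $U$ and let $q>0$. Put $\Omega\coloneqq\C\smallsetminus\bigcup_j\Delta_j$ and $\Omega_0\coloneqq\Omega\cap\bigcup_jD_j$. Then $W^+$ is the union of the open subsets $W'\times\Omega$ and $\bigsqcup_jW_j$, whose intersection is $W'\times\Omega_0$. By excision there is an exact sequence
\[ H^q(W^+,I)\to\bigoplus_{j=1}^mH^q(W_j,I)\to H^{q+1}(W'\times\Omega,\,W'\times\Omega_0;\,I)\ . \]
It suffices to show that the outer terms vanish. By Lemma \ref{lem:global}, the left term is $H^q(W',\pi_\ast I)$ and $\pi_\ast I$ is lf-injective. So it vanishes, because $W'$ is incompressible.

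The space $\Omega_0$ is a disjoint union of $m$ annuli. Up to homotopy relative to $\Omega_0$, the connected space $\Omega$ is obtained from it by attaching $m-1$ arcs. Hence the right term is a sum of $m-1$ copies of $H^q(W'\times\{c\},I)$, where $c$ is any point of $\Omega$. Take for $c$ a real number larger than all the $|z_j|+r$. The formula
\[ \sigma(t)\coloneqq\Big(t,\ c+\max_{\zeta\in Z_t}|\zeta|\Big)\in A_i\times\C \]
defines a continuous section of $U\to U'$. It is defined on all of $U'$, since $U'\subset A_i$. By Lemma \ref{lem:injective}-(4), the local system $\sigma^\ast I$ is lf-injective on $U'$. Over $W'$, the section $\sigma$ is homotopic to $t\mapsto(t,c)$ inside $W'\times[c,\infty)\subset U$. Therefore
\[ H^q(W'\times\{c\},I)\cong H^q(W',\sigma^\ast I)=0\ .\qedhere \]
\end{proof}

\begin{lem}\label{lem:centre}
The point $o$ has arbitrarily small open neighbourhoods $V$ such that $U\cap V$ is incompressible in $U$.
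\end{lem}

\begin{proof}
The sets $V_R\coloneqq\{|x_n|>R\max_{i<n}|x_i|\}$ form a fundamental system of neighbourhoods of $o$. Take $R$ so large that $V_R\cap Z=\emptyset$, and put $W\coloneqq U\cap V_R$. The restriction $\varpi\colon W\to U'$ of $\pi$ is a fibre bundle. Its fibre $W_t$ is the complement of a closed disc containing $Z_t$. The generator of $\pi_1(W_t)\cong\mathbb Z$ maps to the product of the elements of a standard basis of $\pi_1(\C\smallsetminus Z_t)$. Since $e\geqslant1$, this product belongs to a basis. So Lemma \ref{lem:freefactor}, applied with $W'=U'$, gives condition (a).

Let $I$ be lf-injective on $U$. A $1$-cocycle on a free group can be prescribed arbitrarily on a basis. Hence the restriction
\[ H^1(\C\smallsetminus Z_t,I)\to H^1(W_t,I) \]
is surjective. Its source vanishes by Lemma \ref{lem:global}. Thus $R^q\varpi_\ast(I|_W)=0$ for all $q>0$. Moreover $\varpi_\ast(I|_W)$ is lf-injective on $U'$, by Lemma \ref{lem:injective}-(4). It follows that $H^q(W,I)=H^q(U',\varpi_\ast(I|_W))=0$ for $q>0$.
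\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:projective}]
The open subset $U$ of Construction \ref{constr} is disjoint from $Z_0$. It is an Artin stratum by Lemmas \ref{lem:global}, \ref{lem:offcentre} and \ref{lem:centre}.
\end{proof}

\subsection{The general case}

\begin{cor}\label{cor:generic}
Let $X$ be a quasi-projective variety and let $T_0\subset X$ be an irreducible locally closed subvariety. Then $T_0$ has a dense Zariski open subset which is an Artin stratum of $X$.
\end{cor}

\begin{proof}
Embed $X$ in $\bP^N$. Let $Y$ be the closure of $T_0$ in $\bP^N$ and let $n$ be its dimension. By Noether normalization there is a finite surjective morphism $f\colon Y\to\bP^n$. Since the characteristic is zero, $f$ is \'etale on a dense Zariski open subset $Y^\circ$ of $T_0$. The set $Z_0\coloneqq f(Y\smallsetminus Y^\circ)$ is Zariski closed of dimension less than $n$. Let $U\subset\bP^n\smallsetminus Z_0$ be given by Proposition \ref{prop:projective}. Then $T\coloneqq f^{-1}(U)$ is a nonempty Zariski open subset of $Y^\circ$. By Lemma \ref{lem:finite} it is an Artin stratum of $Y$, hence of $\bP^N$, hence of $X$.
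\end{proof}

\section{The main theorem}

\subsection{Existence of Artin stratifications}

\begin{thm}\label{thm:existence}
Every algebraic stratification of a quasi-projective variety $X$ is refined by an Artin stratification.
\end{thm}

\begin{proof}
We use Whitney's lemma: if $T$ is a smooth locally closed subvariety and $Y\subset\overline T\smallsetminus T$ is an irreducible closed subvariety, then $T$ satisfies condition (b) along a smooth dense Zariski open subset of $Y$. See \cite[\S19]{Whi65} and \cite[\S2]{Ver76}.

Let $n=\dim X$. By descending induction we construct Zariski closed subsets
\[ X=Y_n\supset Y_{n-1}\supset\dots\supset Y_{-1}=\emptyset\ ,\qquad\dim Y_d\leqslant d\ , \]
and a partition of $Y_d\smallsetminus Y_{d-1}$ into Artin strata of $X$ of dimension $d$. Assume that $Y_d$ and the strata of dimension greater than $d$ are constructed. In every irreducible component $Y$ of $Y_d$ of dimension $d$, choose a dense Zariski open subset $Y^\circ$ such that:
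\begin{enumerate}[(i)]\itemsep=0.1cm
\item $Y^\circ$ is smooth and meets no other irreducible component of $Y_d$;
\item $Y^\circ$ is contained in one stratum of the given stratification;
\item for every stratum $T$ already constructed, either $Y^\circ\cap\overline T=\emptyset$, or $Y^\circ\subset\overline T$ and $T$ satisfies condition (b) along $Y^\circ$.
\end{enumerate}
These properties pass to dense Zariski open subsets of $Y^\circ$. By Corollary \ref{cor:generic}, one such subset $T_Y$ is an Artin stratum of $X$. By (i), the $T_Y$ are pairwise disjoint and Zariski open in $Y_d$. So $Y_{d-1}\coloneqq Y_d\smallsetminus\bigcup_YT_Y$ is closed of dimension less than $d$.

The resulting stratification refines the given one by (ii). The boundary of $T_Y$ lies in $Y_{d-1}$ by (i), so (iii) gives both the frontier condition and condition (b).
\end{proof}

\subsection{The exit path category}

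\begin{thm}\label{thm:truncated}
Let $P$ be an Artin stratification of a quasi-projective variety $X$. Let $x\in X$, let $y$ be a point of a stratum $T$, and put $G\coloneqq\pi_1(T,y)$. Then $\Map_{\Pi_\infty(X,P)}(x,y)$ is discrete, and there is an isomorphism of $G$-sets
\[ \Map_{\Pi_\infty(X,P)}(x,y)\cong\bigsqcup_{i=1}^rG/H_i\ ,\qquad r\geqslant0\ , \]
where each $H_i\subset G$ is poly-free and $\widehat{H_i}\to\widehat G$ is injective. In particular, the functor $\Pi_\infty(X,P)\to\Pi_1(X,P)$ is an equivalence.
\end{thm}

\begin{proof}
With the notation of Recollection \ref{rec:Whitney}, choose neighbourhoods $B_\varepsilon\subset V\subset B$ of $x$ such that $W\coloneqq T\cap V$ is incompressible in $T$. The composite
\[ T\cap B_\varepsilon\longrightarrow W\longrightarrow T_x \]
is a map over $T$ and a homotopy equivalence. By Lemma \ref{lem:mapping}, the local system $h_x|_T$ is therefore a retract of the local system of homotopy fibres of $W\to T$. By condition (a), the latter is the $G$-set $\bigsqcup G/H$, where $H$ runs over the fundamental groups of the components of $W$. A retract of a $G$-set is a union of some of its orbits, and the theorem follows.
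\end{proof}

\begin{warning}
The conclusion is not stable under further refinement. If a point of an aspherical stratum of dimension at least $2$ is made into a new stratum, then its complement is not aspherical. Theorem \ref{thm:existence} says that Artin stratifications are cofinal.
\end{warning}

\begin{rem}\label{rem:K3}
Let $X$ be a K3 surface containing no curve. The open stratum of any analytic stratification of $X$ is the complement of a finite set. It is simply connected with $\pi_2\neq0$. So no analytic stratification of $X$ has an ordinary category as its exit path $\infty$-category.
\end{rem}

\section{Consequences}

Except in Corollary \ref{cor:Beilinson}, $P$ denotes an Artin stratification of a quasi-projective variety $X$.

\subsection{Exodromy with an ordinary category}

\begin{cor}
\hfill
\begin{enumerate}\itemsep=0.2cm
\item For every compactly generated $\infty$-category $\cE$ we have
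\[ \Cons_P(X;\cE)\simeq\Fun\big(\Pi_1(X,P),\cE\big)\ . \]
\item For every ring $R$, the $\infty$-category $\Cons_P(X;\cD(R))$ is the unbounded derived $\infty$-category of the abelian category of all $P$-constructible sheaves of $R$-modules.
\item The space $X$ is homotopy equivalent to the classifying space of $\Pi_1(X,P)$.
\end{enumerate}
\end{cor}

\begin{proof}
Point (1) combines Theorems \ref{intro:exodromy} and \ref{thm:truncated}. Point (2) follows from (1), since $\Fun(C,\cD(R))\simeq\cD(\Fun(C,\mathrm{Mod}_R))$ for every small ordinary category $C$; see \cite[\S2.4]{OJ20}. Point (3) follows from Theorem \ref{thm:truncated} and \cite[Corollary A.9.4]{HA}.
\end{proof}

\subsection{Derived categories of perverse sheaves}

For sheaves of finite rank, the previous corollary is not enough. This is where condition (b) of Definition \ref{def:incompressible} is used.

\begin{thm}\label{thm:fixed}
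For every field $k$ and every perversity $p$, the realization functor
\[ \cD^b\big(\Perv^p_P(X;k)\big)\to\cD^b_P(X;k) \]
is an equivalence.
\end{thm}

\begin{proof}
By Theorem \ref{thm:perversities} we may assume that $p=0$. We check condition (2) of Lemma \ref{lem:criterion}. Let $F$ and $F'$ be $P$-constructible sheaves with finite dimensional stalks, and let $\alpha\colon F\to F'[q]$ with $q>0$.

For every stratum $T$, embed $F'|_T$ into an lf-injective local system $I_T$. This gives a monomorphism
\[ F'\to J\coloneqq\bigoplus_Tj_{T,\ast}I_T\ . \]
For $i>0$, the stalk of $R^ij_{T,\ast}I_T$ at $x$ is the colimit of the groups $H^i(T\cap V,I_T)$ over the neighbourhoods $V$ of $x$. It vanishes by condition (2) of Definition \ref{def:Artin}. Hence $J=\bigoplus_TRj_{T,\ast}I_T$, and by adjunction
\[ \Hom(F,J[q])=\bigoplus_TH^q\big(T,(F|_T)^\vee\otimes I_T\big)\ . \]
This group vanishes by Lemma \ref{lem:injective}-(1) and condition (1) of Definition \ref{def:Artin}.

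Consider the subsheaves $J_\lambda\coloneqq\bigoplus_Tj_{T,\ast}L_T$ of $J$, where $\lambda=(L_T)$ runs over the families of local systems of finite rank with $F'|_T\subset L_T\subset I_T$. They contain $F'$. The stalk of $j_{T,\ast}L_T$ at $x$ is $H^0(T_x,L_T)$, and $T_x$ has finitely many components. So the $J_\lambda$ are $P$-constructible with finite dimensional stalks, and $J$ is their filtered union.

Finally, $\Pi_\infty(X,P)$ is a finite $\infty$-category. So for $K\in\Cons_P(X;\cD(k))$, the complex $\mathrm{RHom}(F,K)$ is obtained by finite limits from complexes $\mathrm{RHom}(F_x,K_y)$, functorially in $K$. It therefore commutes with filtered colimits in $K$. It follows that $F'\to J_\lambda$ kills $\alpha$ for some $\lambda$.
\end{proof}

\begin{cor}\label{cor:Beilinson}
In the settings (ii) and (iii) of Notation \ref{not:settings}, the realization functor $\cD^b(\Perv^p(X;k))\to\cD^b_c(X;k)$ is an equivalence for every variety $X$ and every perversity $p$.
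\end{cor}

\begin{proof}
The standard $t$-structure is faithful by \cite[Theorem 3(b)]{Nor02} in the setting (ii), and by \cite[Theorem 1.1]{Bar20} in the setting (iii). Apply Theorem \ref{thm:perversities}.
\end{proof}

\begin{rem}
For a complex quasi-projective variety, the corollary also follows from Theorems \ref{thm:existence} and \ref{thm:fixed}, since condition (3) of Lemma \ref{lem:criterion} can be checked one object at a time. In that case we obtain the theorems of Nori and Beilinson without using either of them.
\end{rem}

\subsection{Sheaves of $\pi$-finite spaces}

Let $\Cons_P^\pi(X)\subset\Cons_P(X;\Spc)$ be the full subcategory of sheaves with $\pi$-finite stalks. It is stable under finite limits. By Theorem \ref{thm:truncated}, $h_x$ is a sheaf of sets. Let $\Lambda_x$ be the poset of its $P$-constructible quotients with finite stalks. It is cofiltered, because two such quotients are dominated by the image of $h_x$ in their product.

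\begin{thm}\label{thm:profinite}
For every $x\in X$ and every $F\in\Cons_P^\pi(X)$, the natural map
\begin{equation}\label{eq:pro}
\colim_{Q\in\Lambda_x^{\mathrm{op}}}\Map(Q,F)\longrightarrow\Map(h_x,F)\simeq F_x
\end{equation}
is an equivalence. Consequently:
\begin{enumerate}\itemsep=0.2cm
\item every $F\in\Cons_P^\pi(X)$ receives an effective epimorphism from a $P$-constructible sheaf of finite sets;
\item for $x,y\in X$, the space of natural transformations between the stalk functors $x^\ast,y^\ast\colon\Cons_P^\pi(X)\to\Spc$ is the set $\lim_{Q\in\Lambda_x}Q_y$.
\end{enumerate}
\end{thm}

\begin{proof}
We first treat $F=j_{T,\ast}L$, where $L$ is a local system of $\pi$-finite spaces on a stratum $T$. This sheaf lies in $\Cons_P^\pi(X)$ by Recollection \ref{rec:Whitney}. We have $\Map(Q,F)\simeq\Map(Q|_T,L)$. Every finite quotient $Q_0$ of the local system $h_x|_T$ is the restriction of some $Q\in\Lambda_x$, namely of the image of $h_x\to j_{T,\ast}Q_0$. So the colimit can be computed over the finite quotients of $h_x|_T$.

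Write $h_x|_T=\bigsqcup_iG/H_i$ as in Theorem \ref{thm:truncated}. The quotients $\bigsqcup_iG/H_iN$ are cofinal, where $N$ runs over the normal subgroups of finite index of $G$. We must therefore show, for $H=H_i$, that
\[ \colim_N\Gamma(B(HN),L)\to\Gamma(BH,L) \]
is an equivalence. The automorphisms of a $\pi$-finite space form a $\pi$-finite space. So $L$ is pulled back from a map $K_1\to K_0$ of $\pi$-finite spaces, and $\Gamma(-,L)$ is a fibre of $\Map(-,K_1)\to\Map(-,K_0)$. It is thus enough to treat $\Map(-,K)$ for $K$ $\pi$-finite. The groups $HN$ have finite index in $G$, so they are good. Recollection \ref{rec:groups}-(2) gives
\begin{align*}
\colim_N\Map(B(HN),K)&\simeq\colim_{N'\subset N}\Map\big(B(HN/N'),K\big)\\
&\simeq\colim_N\Map\big(B(H/(H\cap N)),K\big)\ ,
\end{align*}
where the second step restricts to the cofinal family $N'=N$. Since $\widehat H\to\widehat G$ is injective, the $H\cap N$ are cofinal among the normal subgroups of finite index of $H$. Since $H$ is good, the last colimit is $\Map(BH,K)$.

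\smallskip

Now let $F$ be arbitrary. For a closed union of strata $i\colon Y\hookrightarrow X$, put $F_Y\coloneqq i_\ast i^\ast F$. We show by induction on the number of strata of $Y$ that \eqref{eq:pro} is an equivalence on $F_Y$, for all $F\in\Cons_P^\pi(X)$. If $Y$ is empty, then $F_Y$ is the terminal sheaf and this is clear. Otherwise let $T$ be a stratum which is open in $Y$, and put $Y'\coloneqq Y\smallsetminus T$ and $F'\coloneqq j_{T,\ast}(F|_T)$. The open-closed decomposition of $Y$ \cite[\S A.8]{HA} gives
\[ F_Y\simeq F'\times_{F'_{Y'}}F_{Y'}\ . \]
Both sides of \eqref{eq:pro} preserve finite limits, so the induction step follows from the first case. Taking $Y=X$ proves that \eqref{eq:pro} is an equivalence.

For (1), choose a point $x$ in each stratum. Each element of $\pi_0(F_x)$ is in the image of a map $Q\to F$ with $Q\in\Lambda_x$. The coproduct of these finitely many maps is surjective on $\pi_0$ of all stalks, because the strata are connected. Point (2) follows from \eqref{eq:pro} and the Yoneda lemma.
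\end{proof}

\begin{rem}
By the stratified Riemann existence theorem of \cite{BGH18}, $\Cons_P^\pi(X)$ is also the $\infty$-category of $P$-constructible \'etale sheaves of spaces. In the language of that paper, point (2) says that the $P$-stratified \'etale homotopy type of $X$ has no higher morphisms.
\end{rem}

\end{document}
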